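\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\gr}{\nabla}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Non-uniqueness in the Calder\'on problem for \\ complex-valued conductivities in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R30, 35J46, 35B60, 30C62}
\keywords{Calder\'on problem, complex conductivity, Beltrami systems, unique continuation}

\begin{document}

\begin{abstract}
We show that the uniqueness theorem of Astala and P\"aiv\"arinta does not extend to complex-valued conductivities, even at arbitrarily small contrast.
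In any bounded Lipschitz domain in $\R^2$, there are uncountably many scalar conductivities that are uniformly close to $1$, equal $1$ near the boundary, and have the same Dirichlet-to-Neumann map.
Unique continuation also fails in this class.
The proofs rest on a reduction of the conductivity equation to a vector-valued Beltrami system, combined with convex integration and an iteration over a tree of annuli.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the recovery of a complex-valued coefficient $\gamma$ in the planar equation
\begin{equation}
\label{ePDE}
\dv(\gamma \gr u) = 0
\end{equation}
from boundary measurements.
We prove that recovery is impossible for bounded measurable $\gamma$, no matter how close $\gamma$ is to a constant.

We begin with the relevant definitions.
Let $\Omega \subset \R^2$ be a bounded Lipschitz domain, and let $\gamma \in L^\infty(\Omega;\C)$ satisfy $\re\gamma \ge c > 0$.
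Each $\varphi \in H^{1/2}(\del\Omega)$ is the trace of a unique solution $u_\varphi \in H^1(\Omega)$ to \eqref{ePDE}.
The \emph{Dirichlet-to-Neumann map} is the symmetric bilinear form
$$\Lambda_\gamma(\varphi,\psi) = \int_\Omega \gamma \gr u_\varphi \cdot \gr u_\psi .$$
Calder\'on's problem \cite{Cal80} asks whether $\Lambda_\gamma$ determines $\gamma$.
Complex coefficients arise whenever the measurements use alternating current, since the imaginary part of $\gamma$ is then the frequency times the permittivity.
A related question is whether \eqref{ePDE} has the \emph{unique continuation property}, meaning that a solution which vanishes on an open set must vanish identically.

For real-valued $\gamma$ in the plane, both questions have been answered.
Uniqueness was proved by Nachman \cite{Nac96} for $\gamma \in W^{2,p}$, $p>1$, by Brown and Uhlmann \cite{BU97} for $\gamma \in W^{1,p}$, $p>2$, and by Astala and P\"aiv\"arinta \cite{AP06} for all $\gamma \in L^\infty$.
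Unique continuation for $\gamma \in L^\infty$ follows from the theory of quasiregular mappings, see \cite{AIM09, Ale12}.

For complex-valued $\gamma$, the known uniqueness theorems require regularity or special structure.
Francini \cite{Fra00} treated $\gamma \in W^{2,\infty}$ with small imaginary part, and the method of Bukhgeim \cite{Buk08} removed the smallness assumption.
That method applies to Schr\"odinger potentials, and the corresponding problem has since been studied for unbounded potentials in \cite{BTW20, Fei26}.
Lakshtanov, Tejero, and Vainberg \cite{LTV17} proved uniqueness for Lipschitz $\gamma$, while Beretta and Francini \cite{BF11} treated coefficients that are piecewise constant on a known partition.
To the best of our knowledge, the case $\gamma \in L^\infty$ has remained open, even when $\|\gamma - 1\|_{L^\infty}$ is small.
The planar counterexamples that we know of use either anisotropy, where a change of variables is an obstruction \cite{Syl90}, or degenerate coefficients \cite{ALP16}.

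Vector-valued Beltrami systems appear in the work of Davey, Kenig, and Wang \cite{DKW20}.
They rewrite a complex-valued drift equation as a $2 \times 2$ Beltrami system, remove the real part of the coefficient by scalar methods, and are left with an off-diagonal coupling.
When this coupling is small, a finite iteration leads to unique continuation estimates close to those of the real case.
A similar reduction applies to \eqref{ePDE}.
If we write locally $\gamma \gr u = i(\gr v)^\perp$ and set $F = \frac12(u+v, \bar u - \bar v)$, then
\begin{equation}
\label{vecEqn}
\dbar F = \begin{bmatrix} 0 & \mu \\ \bar\mu & 0 \end{bmatrix} \ol{\del F}, \qquad \mu = \frac{1-\gamma}{1+\gamma}.
\end{equation}
When $\mu$ is real, this system splits into the two scalar equations for $F_1 \pm F_2$ that are used in \cite{AP06}.
In contrast to \cite{DKW20}, the coupling in \eqref{vecEqn} lies in the principal part.
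We will see that an arbitrarily small complex coupling makes the system as flexible as the differential inequality $|\dbar F| \le c|\del F|$ with $c$ small.
This leads to our main result.

\begin{thm}
\label{mainThm}
Let $\Omega \subset \R^2$ be a bounded Lipschitz domain and let $\eps > 0$.
There is an uncountable family of distinct conductivities $\gamma \in L^\infty(\Omega;\C)$ that satisfy $\|\gamma - 1\|_{L^\infty(\Omega)} < \eps$, equal $1$ outside a common compact subset of $\Omega$, and all have the same Dirichlet-to-Neumann map.
\end{thm}

\begin{rem}
The family can be parametrized by a complex analytic set of arbitrarily large dimension, and it accumulates in $L^\infty$ at one of its members.
Multiplying by a constant gives examples in which the conductivity and the permittivity are both positive and uniformly close to prescribed values.
\end{rem}

Thus the reality assumption in \cite{AP06} cannot be dropped, and the regularity assumption in \cite{LTV17} cannot be replaced by smallness.
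Our examples are discontinuous, so we make no claim about continuous or H\"older conductivities.
We also do not claim that the common Dirichlet-to-Neumann map is that of a constant conductivity.

The first step of the construction gives the following theorem, which is of independent interest.

\begin{thm}
\label{UCThm}
For every $\eps > 0$, there exists $\gamma \in L^\infty(\R^2;\C)$, with $\|\gamma - 1\|_{L^\infty} < \eps$ and $\gamma = 1$ outside a compact set, for which \eqref{ePDE} has a non-trivial solution in $H^1_{loc}(\R^2)$ that vanishes on an open disc.
\end{thm}

To pass from Theorem \ref{UCThm} to Theorem \ref{mainThm}, we build a conductivity whose solutions, restricted to a Cantor set $K$, span a finite-dimensional space.
We then multiply the conductivity by $(1+w)^2$, where $w$ is the potential of a measure on $K$.
This changes the Dirichlet-to-Neumann map by a form of bounded rank, and a dimension count produces many $w$ for which there is no change at all.

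Several ingredients come from elsewhere.
Alternating between the two components of $F$ is the device that Rosay \cite{Ros10} and Coffman and Pan \cite{CP12} used to violate strong unique continuation for vector-valued Beltrami inequalities, in the tradition of Pli\'s \cite{Pli63}.
The convex integration is a one-step case of the method in \cite{MS03}.
Daud\'e, Kamran, and Nicoleau \cite{DKN20} combined a failure of unique continuation with a conformal factor to obtain anisotropic counterexamples with partial data in dimensions three and higher.
Finally, the plan of using a tree of compactly supported potentials to make all solutions constant on a Cantor set, followed by a multiplier, is one that we recall from a preprint on real conductivities in three dimensions \cite{OAI26}.
We cite that work from memory and use none of its results.
What we add is the planar mechanism, the uniform construction in Proposition \ref{silenceProp}, and the finite-rank argument that permits small contrast.

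In Section \ref{BelS}, we set up the Beltrami system, state the convex integration theorem, and prove Theorem \ref{UCThm}.
Section \ref{PotS} shows how to make the potential of a given source compactly supported.
In Section \ref{IterS}, we iterate this procedure and prove Theorem \ref{mainThm}.
The proof of the convex integration theorem is given in Section \ref{ConvS}.

\section{Constructions for Beltrami systems}
\label{BelS}

We identify $\R^2$ with $\C$ and write $B_r$ for the open disc of radius $r$ about $0$.
On $\C^2$, the dot product is bilinear, $|\cdot|$ is the Hermitian norm, and $X^\perp = (-X_2, X_1)$.
For a $\C^2$-valued map $F = (F_1,F_2)$, define
$$u_F = F_1 + \ol{F_2}, \qquad v_F = F_1 - \ol{F_2}, \qquad E_F = \gr u_F, \qquad J_F = i (\gr v_F)^\perp .$$
The map $F \mapsto (u_F,v_F)$ is a real-linear bijection, and $\dv J_F = 0$.
Since $\gr f = \del f \,(1,i) + \dbar f\, (1,-i)$ for any scalar function $f$, we have
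\begin{equation}
\label{EJ}
|E_F + J_F| = 2\sqrt2\, |\del F|, \qquad |E_F - J_F| = 2 \sqrt2\, |\dbar F|, \qquad |(E_F,J_F)| = \sqrt2\, |\gr F|.
\end{equation}
In particular, $J_F = E_F$ wherever $F$ is holomorphic.
For a matrix function $A$, set $L_A = \dv A \gr$.
If $J_F = A E_F$, then $L_A u_F = 0$.

It is convenient to allow a real anisotropy, which will be removed at the end.
For $\delta > 0$, define the compact set of matrices
$$\mathcal C_\delta = \{\gamma G : \gamma \in \C,\ G \text{ real symmetric},\ \det G = 1,\ |\gamma - 1| \le \delta,\ \|G - I\| \le \delta\}.$$
For small $\delta$, the factors $\gamma = \sqrt{\det A}$ and $G$ depend continuously on $A \in \mathcal C_\delta$.
The following theorem converts solutions of a Beltrami inequality into solutions of an equation.

\begin{thm}
\label{convThm}
There are $b_0, C_0 > 0$ so that the following holds for $0 < b \le b_0$.
Let $O \subset \C$ be bounded and open.
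Let $F_0 \in C^1(O;\C^2)$ have bounded gradient and satisfy
\begin{equation}
\label{BelIneq}
\del F_0 \ne 0, \qquad |\dbar F_0| \le \tfrac13 b^2 |\del F_0| \quad \text{in } O.
\end{equation}
Then there is a Lipschitz map $\Psi : \C \to \C^2$, vanishing outside $O$, with the following property.
To each $F \in C^1(O;\C^2)$ with
\begin{equation}
\label{close}
|\gr F - \gr F_0| \le \tfrac12 b^2 |\del F_0| \quad \text{in } O,
\end{equation}
there corresponds a measurable $A_F : O \to \mathcal C_{C_0 b}$ such that $J_{F + \Psi} = A_F E_{F+\Psi}$ a.e.\ in $O$.
If $F^{(k)}$ and $F$ satisfy \eqref{close} and $\gr F^{(k)} \to \gr F$ pointwise, then $A_{F^{(k)}} \to A_F$ a.e.
\end{thm}

It is important that $\Psi$ depends only on $F_0$.
The proof is postponed to Section \ref{ConvS}.

From now on, $\eps \in (0,1)$ is given, and we fix $b \le b_0$ so small that $\delta := C_0 b < \eps/20$.
One further absolute smallness condition on $\delta$ appears in Section \ref{IterS}.
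We call $A : \C \to \mathcal C_\delta$ \emph{admissible} if it is measurable and equals $I$ outside a compact set.
Such an $A$ is symmetric and satisfies $\|A - I\| \le 1/4$.

\begin{lem}
\label{ladder}
There exist $n \in \mathbb N$ and $F_* \in C^1(\C \setminus \{0\};\C^2)$ such that $F_* = (z^{-n},0)$ for $|z| \le 1/2$, $F_* = 0$ for $|z| \ge 1$, and $F_*$ satisfies \eqref{BelIneq} for $0<|z|<1$.
\end{lem}

\begin{proof}
Condition \eqref{BelIneq} is conformally invariant, so we work in the variable $\zeta = \log z = t + i\theta$.
Take $\chi \in C_c^\infty(-1,1)$ with $\chi = 1$ on $[-\frac12,\frac12]$, and let $m \ge 4$ be an integer.
Let $e_k = (1,0)$ if $k - m$ is even and $e_k = (0,1)$ otherwise.
For $-m^{-1/2} \le t < 0$, put $s = t^{-2}$ and
$$F = e^{-|t|^{-3}/3} \sum_{k \ge m} \chi(s-k) e^{-ik^2\theta} e_k .$$
Using $\frac{d}{dt}(-|t|^{-3}/3) = -s^2$ and $\frac{ds}{dt} = 2s^{3/2}$, we find that
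$$(\del_t \pm i\del_\theta) F = e^{-|t|^{-3}/3} \sum_{k \ge m} \left[ (\pm k^2 - s^2)\chi(s-k) + 2 s^{3/2}\chi'(s-k) \right] e^{-ik^2\theta} e_k.$$
At most two consecutive indices contribute, and they occupy different components.
Both satisfy $|k^2 - s^2| \le 3s$, and one of them has $\chi(s-k) = 1$ and $\chi'(s-k) = 0$.
It follows that $\del F \neq 0$ and $|\dbar F| \le C s^{-1/2}|\del F|$.
Since $s \ge m$, we obtain \eqref{BelIneq} for large $m$.

Set $n = m^2$.
At $t = -m^{-1/2}$, the map $F$ agrees to first order with $c\,e^{-n\zeta}(1,0)$ for some $c>0$, and we extend it to smaller $t$ by this formula.
As $t \uparrow 0$, both $F$ and $\gr F$ tend to zero, and we extend $F$ by zero to $t \ge 0$.
Since $\exp(-m^{-1/2}) > 1/2$, the map $F_* = F/c$ has the required properties.
\end{proof}

The integer $n$ is now fixed.
The real anisotropy is removed by solving a scalar Beltrami equation.
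If $A = \gamma G$ is admissible, the measurable Riemann mapping theorem gives a quasiconformal homeomorphism $\Phi : \C \to \C$ with $D\Phi\, G\, D\Phi^T = (\det D\Phi) I$ a.e.
Such a map preserves null sets and $H^1_{loc}$; see \cite[Chapters 3, 5, and 16]{AIM09} for these facts.
By a change of variables, for any bounded scalar function $g$,
\begin{equation}
\label{iso}
L_{gA} u = 0 \ \text{ in } O \quad \iff \quad \dv\left( [(g\gamma)\circ\Phi^{-1}] \gr (u \circ \Phi^{-1}) \right) = 0 \ \text{ in } \Phi(O).
\end{equation}
The same is true if $\Phi$ is followed by a translation and a dilation.

\begin{proof}[Proof of Theorem \ref{UCThm}]
Let $F_0(z) = F_*(1/z)$.
This map vanishes in $B_1$, equals $(z^n,0)$ outside $B_2$, and satisfies \eqref{BelIneq} in $O = \{1<|z|<2\}$.
Apply Theorem \ref{convThm} with $F = F_0$, and extend $A = A_{F_0}$ by $I$.
Then $u = u_{F_0+\Psi}$ is locally Lipschitz, solves $L_A u = 0$ in $\C$, vanishes in $B_1$, and equals $z^n$ outside $B_2$.
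The conclusion follows from \eqref{iso} with $g = 1$.
\end{proof}

\section{Compactly supported potentials}
\label{PotS}

Let $A$ be admissible and let $Y \in L^2(\C;\C^2)$.
By the Lax--Milgram lemma, there is a solution to $L_A w = \dv Y$ in $\C$ with $\|\gr w\|_{L^2} \le 2\|Y\|_{L^2}$.
Up to constants, it is the only solution with $\gr w \in L^2$.
Suppose that $A = I$ and $\dv Y = 0$ outside $\ol{B_\rho}$.
Then, after subtracting a constant,
\begin{equation}
\label{expand}
w = \sum_{k \ge 1} \left(\alpha_k z^{-k} + \beta_k \bar z^{-k}\right) \quad \text{for } |z|>\rho.
\end{equation}
That is, $w = u_F$ for a holomorphic map $F$ on $\{|z|>\rho\}$ that vanishes at infinity.

A \emph{source} is a compactly supported $f \in L^2$ with $\int f = 0$.
Every source has the form $\dv Y$ with $Y \in L^2$, and we write $P_A f$ for the corresponding solution, normalized by \eqref{expand}.
We say that $f$ is \emph{silent} for $A$ if $P_A f$ has compact support.
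In that case, by analyticity, $P_A f$ vanishes outside any closed disc whose exterior has $A = I$ and $f = 0$.
Consequently, $f$ remains silent when $A$ is modified outside such a disc.

The next proposition makes any source with enough vanishing moments silent.
The size of the annulus that is used does not depend on the source or on $A$.

\begin{prop}
\label{silenceProp}
There exist $\rho \in (0,1/4)$, $R \ge 6$, and a family $\mathcal G$ of admissible matrices with the following properties.
\begin{enumerate}
\item[(i)] The family contains $I$, its members equal $I$ outside $\{1<|z|<4R\}$, and it is precompact in $L^1(B_{4R})$.
\item[(ii)] Suppose that $A$ is admissible, $f$ is a source, $A = I$ and $f = 0$ outside $\ol{B_\rho}$, and $P_A f = O(|z|^{-n-1})$ at infinity.
Then there is $A' \in \mathcal G$ such that $f$ is silent for the matrix that equals $A$ in $B_1$ and $A'$ outside $B_1$.
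\end{enumerate}
\end{prop}

\begin{proof}
In this proof, $C$ depends only on $n$.
We choose constants $\kappa$, $\eta$, $R$, $\rho$ in this order, depending only on $b$ and $n$.
Write $P_A f = u_F$ on $\{|z|>\rho\}$, where $F$ is holomorphic and $F = O(|z|^{-n-1})$.
If $F \equiv 0$, take $A' = I$.
Otherwise, we use a small disc to add a multipole of order $n$ to $F$.
This multipole dominates near $|z| = R$, where Lemma \ref{ladder} takes over.

\smallskip
\noindent\emph{Step 1: Choice of the disc.}
Let $d(z) = \min\{|z|-1, 1\}$.
The maximum principle for $z^{n+2}F'$ shows that
$$|F'(z)| \le (2/|z|)^{n+2} \max_{|y| = 2}|F'(y)| \quad \text{for } |z| \ge 2.$$
Therefore, the supremum of $d^{n+1}|F'|$ over $\{|z| \ge 1\}$ is attained at a point $z_0$ with $1<|z_0| \le 2$.
After multiplying $f$ by a positive constant, we may assume that this supremum is $1$.
With $d_0 = d(z_0)$, we then have $|F'(z_0)| = d_0^{-n-1} \ge 1$ and
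\begin{equation}
\label{Fbounds}
|F'(z)| \le 2^{n+1}|F'(z_0)| \ \text{ for } |z-z_0| \le d_0/2, \qquad |F(z)| \le C|z|^{-n-1} \ \text{ for } |z| \ge 2.
\end{equation}
For $\kappa \le 1/4$, let $D$ be the disc with center $z_0$ and radius $\lambda = \kappa d_0$.
Note that $\ol D \subset \{1<|z|<3\}$.

\smallskip
\noindent\emph{Step 2: Adding the multipole.}
Let $h = (z-z_0)^{-n}$, and let $q$ be the solution to $L_A q = -\dv((A-I)\gr h)$ normalized by \eqref{expand}.
Then $L_A(h+q) = 0$ away from $z_0$, and $\|\gr q\|_{L^2} \le C\rho$.
For $|z|>\rho$, write $q = u_H$ with $H$ holomorphic and $H(\infty) = 0$.
Since $\rho<1/4$, it follows that
\begin{equation}
\label{Hbounds}
|H| + |H'| + |H''| \le C\rho \quad \text{for } |z| \ge 1/2.
\end{equation}
Fix a smooth $\psi$ with $\psi = 0$ on $B_{1/4}$ and $\psi = 1$ outside $B_{1/2}$.
For $\eta \in (0,1)$ and $|z|>\rho$, set
$$F^1 = F + \eta H + \eta\, \psi\left(\frac{z-z_0}{\lambda}\right)(h,0).$$
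This map is holomorphic outside $D$.
We rescale it by defining
$$\hat F(y) = \frac{F^1(z_0+\lambda y)}{\lambda |F'(z_0)|} \quad \text{for } |y| \le 1, \qquad e = \frac{F'(z_0)}{|F'(z_0)|}.$$
The last term of $F^1$ contributes $\eta\kappa^{-n-1}\psi(y)(y^{-n},0)$ to $\hat F$.
Hence \eqref{Fbounds}, \eqref{Hbounds}, and Cauchy's estimates give
\begin{equation}
\label{hatBound}
|\gr(\hat F - y e)| + |\gr^2 \hat F| \le C(\kappa + \eta\kappa^{-n-1}) \le b^2/10 \quad \text{in } \ol{B_1},
\end{equation}
once $\kappa$ and then $\eta$ are chosen small enough.

Fix a finite $b^2/10$-net $\{e^j\}$ in the unit sphere of $\C^2$.
For each $j$, let $\Psi^j$ be given by Theorem \ref{convThm} for the linear map $y e^j$ on $B_1$.
If $|e - e^j| \le b^2/10$, then $\hat F$ satisfies \eqref{close} relative to $ye^j$.
For such a $j$, define
$$F^2(z) = F^1(z) + \lambda|F'(z_0)|\, \Psi^j\left(\frac{z-z_0}{\lambda}\right), \qquad A'(z) = A_{\hat F}\left(\frac{z-z_0}{\lambda}\right) \ \text{ for } z \in D.$$
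Then $F^2 = F^1$ outside $D$, and $J_{F^2} = A' E_{F^2}$ a.e.\ in $D$.

\smallskip
\noindent\emph{Step 3: Cutting off the potential.}
For $|z| \ge 3$, write $F^2 = \eta(z^{-n},0) + Q$.
The map $Q$ is holomorphic, and $|Q| \le C(|z|^{-n-1} + \rho)$ by \eqref{Fbounds} and \eqref{Hbounds}.
Take $R \ge 6$ and $\rho = R^{-n-1}$, so that $|Q| \le CR^{-n-1}$ for $|z| \ge R/2$.
Fix a smooth $\phi$ that equals $1$ near $[0,1]$ and $0$ near $[2,\infty)$.
For $|z| \ge R$, set
$$F_0(z) = \eta (4R)^{-n} F_*\left(\frac{z}{4R}\right), \qquad F^3(z) = F_0(z) + \phi(|z|/R)\, Q(z).$$
Then $F^3 = F^2$ near $|z| = R$, and $F^3 = F_0$ for $|z| \ge 2R$.
For $R \le |z| \le 2R$, we have $F_0 = \eta(z^{-n},0)$ and
\begin{equation}
\label{outerBound}
|\gr(F^3 - F_0)| + R\,|\gr^2(F^3 - F_0)| \le C R^{-n-2} \le \frac{C}{\eta R}|\del F_0|.
\end{equation}
Choose $R$ so large that $C/(\eta R) \le b^2/2$.
Then \eqref{BelIneq} and \eqref{close} hold for $F_0$ and $F^3$ in $O = \{R<|z|<4R\}$.
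Let $\Psi$ and $A_{F^3}$ be given by Theorem \ref{convThm}.
Set $A' = A_{F^3}$ in $O$ and $A' = I$ outside $D \cup O$.

The map $F^\sharp$ that equals $F^2$ for $\rho<|z|\le R$ and $F^3+\Psi$ for $|z| \ge R$ is locally Lipschitz.
It vanishes for $|z| \ge 4R$ and satisfies $J_{F^\sharp} = A'E_{F^\sharp}$ a.e.
Thus $w = u_{F^\sharp}$ solves $L_{A'}w = 0$ in $\{|z|>\rho\}$.
For $\rho<|z|<1$, we have $w = P_A f + \eta(h+q)$.
This formula extends $w$ to a solution of $L_A w = f$ in $B_1$.
So $w$ is a compactly supported potential of $f$ for the combined matrix, which proves (ii).

\smallskip
\noindent\emph{Step 4: Compactness.}
Let $\mathcal G$ consist of $I$ and all matrices $A'$ obtained in this way.
Given a sequence of such $A'$, we pass to a subsequence along which $j$ is constant and $z_0$ and $\lambda$ converge.
By \eqref{hatBound} and \eqref{outerBound}, we may also assume that $\gr \hat F$ and $\gr F^3$ converge uniformly.
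The maps $F_0$, $\Psi$, and $\Psi^j$ are fixed, so Theorem \ref{convThm} shows that $A_{\hat F}$ and $A_{F^3}$ converge a.e.
These matrices are uniformly bounded.
Since translations and dilations act continuously on $L^1$, the matrices $A'$ converge in $L^1(B_{4R})$.
If $\lambda \to 0$, the contribution of $D$ simply tends to zero.
This proves (i).
\end{proof}

\section{Non-uniqueness}
\label{IterS}

We first apply Proposition \ref{silenceProp} repeatedly to construct one conductivity whose solutions are highly constrained on a Cantor set.
We then perturb this conductivity to prove Theorem \ref{mainThm}.

Both parts use the following standard estimate \cite{Mey63}, which is a consequence of the Calder\'on--Zygmund estimate for the Laplacian and a Neumann series.
If $\delta$ is smaller than an absolute constant, $A$ is admissible, and $2 \le p \le 4$, then
\begin{equation}
\label{Meyers}
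w \in H^1_0(B_2),\ \ L_A w = \dv Y \quad \Longrightarrow \quad \|\gr w\|_{L^p(B_2)} \le C\|Y\|_{L^p(B_2)}.
\end{equation}
We assume that $\delta$ is this small.
Define
$$\mathcal V(A) = \{u \in H^1(B_2) : L_A u = 0 \text{ in } B_2\}.$$
Suppose that $A = I$ outside $B_1$.
Applying \eqref{Meyers} to the difference between $u \in \mathcal V(A)$ and the harmonic function with the same trace, we see that $u \in W^{1,4}_{loc}(B_2)$.
In particular, $u$ is continuous.

\subsection{The iteration}

With $\rho$ and $R$ from Proposition \ref{silenceProp}, set
$$\sigma = \frac{\rho}{4R}, \qquad r = \frac{\sigma^{2n+1}}{4}, \qquad S_\pm(z) = r(z \pm 2), \qquad T_j = \{\sigma^{j+1}<|z|<\sigma^j\} \ \text{ for } 0 \le j \le 2n.$$
The discs $S_\pm(\ol{B_1})$ are disjoint and lie in $B_{\sigma^{2n+1}}$.
For a word $s = s_1 \cdots s_k$ in the letters $\pm$, let $|s| = k$, $S_s = S_{s_1}\circ\cdots\circ S_{s_k}$, and $D_s = S_s(B_1)$.
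We obtain the Cantor set
$$K = \bigcap_{k \ge 0} \bigcup_{|s| = k} \ol{D_s}.$$
The annuli $S_s(T_j)$ are pairwise disjoint, and each is the image of $\{\rho<|z|<4R\}$ under a translation and a dilation.
By a \emph{copy} of $A' \in \mathcal G$ on such an annulus, we mean $A'$ composed with the inverse of this map.
Let $\mathcal M_k$ be the space of sources that are linear combinations of the indicator functions of the discs $D_s$ with $|s| = k$.

\begin{prop}[Finite trees]
\label{finiteProp}
For every $k \ge 0$, there is an admissible $A_k$ whose silent sources in $\mathcal M_k$ form a subspace of codimension at most $2n$.
On each annulus $S_s(T_j)$, the matrix $A_k$ is a copy of a member of $\mathcal G$, and it equals $I$ outside these annuli.
\end{prop}

\begin{proof}
Since $\mathcal M_0 = \{0\}$, we may take $A_0 = I$.
Given $A_k$, let $A = A_k \circ S_\pm^{-1}$ on $D_\pm$ and $A = I$ elsewhere.
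The space $\mathcal M_{k+1}$ contains the direct sum of two rescaled copies of $\mathcal M_k$ with codimension $1$.
A source that is silent in either copy is silent for $A$.
Therefore, the sources in $\mathcal M_{k+1}$ that are silent for $A$ have codimension at most $4n+1$.

We now modify $A$ on $T_j$ for $j = 2n, 2n-1, \ldots, 0$ in turn.
Before the step with index $j$, we have $A = I$ for $|z|>\sigma^{j+1}$.
If the codimension is already at most $2n$, we do nothing.
Otherwise, some $f \in \mathcal M_{k+1}$ is not silent but satisfies the $2n$ linear conditions $\alpha_1 = \beta_1 = \cdots = \alpha_n = \beta_n = 0$ in the expansion \eqref{expand} of $P_A f$.
After a dilation, Proposition \ref{silenceProp} provides a copy of a member of $\mathcal G$ on $T_j$ that makes $f$ silent.
Sources that were silent remain so, and hence the codimension decreases by at least one.
After these $2n+1$ steps, it is at most $2n$.
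The resulting matrix is $A_{k+1}$.
\end{proof}

\begin{prop}[The infinite tree]
\label{limitProp}
There is an admissible $A$, equal to $I$ outside $B_1$, for which the space $\{u|_K : u \in \mathcal V(A)\}$ has dimension at most $2n+1$.
\end{prop}

\begin{proof}
By the precompactness of $\mathcal G$ and a diagonal argument over the annuli, a subsequence of $A_k$ converges a.e.
The limit $A$ is admissible because $\mathcal C_\delta$ is closed.
We work along this subsequence.

If $f \in \mathcal M_k$ is silent for $A_k$, then $P_{A_k} f$ is supported in $\ol{B_1}$.
By the symmetry of $A_k$, every $u \in \mathcal V(A_k)$ satisfies
$$\int fu = -\int A_k \gr (P_{A_k}f) \cdot \gr u = 0.$$
The silent sources have codimension at most $2n+1$ in the span of the indicator functions of the discs $D_s$ with $|s| = k$.
It follows that the vectors of averages $\big(|D_s|^{-1}\int_{D_s}u\big)_{|s| = k}$, with $u \in \mathcal V(A_k)$, span a space of dimension at most $2n+1$.

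Take any $u_1, \ldots, u_{2n+2} \in \mathcal V(A)$ and $x_1, \ldots, x_{2n+2} \in K$.
Let $u_i^k \in \mathcal V(A_k)$ have the same trace as $u_i$.
Then $L_{A_k}(u_i^k - u_i) = \dv((A - A_k)\gr u_i)$, and $(A - A_k)\gr u_i \to 0$ in $L^4$ by dominated convergence.
By \eqref{Meyers} and Morrey's inequality, $u_i^k \to u_i$ uniformly on $\ol{B_1}$.
Let $a^k_{il}$ be the average of $u_i^k$ over the disc $D_s$ with $|s| = k$ that contains $x_l$.
We have shown that $\det(a^k_{il}) = 0$, and $a^k_{il} \to u_i(x_l)$.
Hence $\det(u_i(x_l)) = 0$ for all such choices, which is the assertion.
\end{proof}

\subsection{The multiplier}

For the rest of this section, $A$ is the matrix from Proposition \ref{limitProp} and $\mathcal V = \mathcal V(A)$.
The next lemma supplies many bounded potentials with sources on $K$.

\begin{lem}
\label{WLemma}
There exist $p \in (2,4]$ and an infinite-dimensional complex vector space $\mathcal W \subset W^{1,p}(B_2)$ with the following properties.
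Each $w \in \mathcal W$ vanishes outside $B_1$, and there is a complex measure $\nu_w$ on $K$ such that
\begin{equation}
\label{wEqn}
-\int A \gr w \cdot \gr \phi = \int \phi \, d\nu_w \quad \text{for all } \phi \in W^{1,p}_0(B_2).
\end{equation}
\end{lem}

\begin{proof}
Let $\nu$ be the probability measure on $K$ with $\nu(\ol{D_s}) = 2^{-|s|}$.
It gives mass at most $Ct^{2a}$ to any disc of radius $t$, where $2a = \log 2/\log(1/r)$.
Therefore $\int |x-y|^{-a} d\nu(y)$ is bounded in $x$, and H\"older's inequality gives
$$\left(\int |x-y|^{-1} d\nu(y)\right)^p \le C\int |x-y|^{-p+a(p-1)} d\nu(y).$$
Choose $p \in (2,4]$ with $p - a(p-1) < 2$, so that the right-hand side is integrable over $B_2$.
For $g \in C(K)$, we then have $g\nu = \dv Y$ with
$$Y(x) = \frac1{2\pi}\int \frac{x-y}{|x-y|^2}\, g(y)\, d\nu(y) \in L^p(B_2).$$
By \eqref{Meyers}, there is $w \in W^{1,p}_0(B_2)$ with $L_A w = g\nu$.
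Since $W_0^{1,p}(B_2)$ embeds in $C(\ol{B_2})$, \eqref{wEqn} holds with $\nu_w = g\nu$.
The map $g \mapsto w$ is linear and injective.

Let $\mathcal W$ be the set of those $w$ for which $\int u g \, d\nu = 0$ for all $u \in \mathcal V$.
By Proposition \ref{limitProp}, this imposes finitely many conditions on $g$, so $\mathcal W$ is infinite-dimensional.

It remains to show that $w \in \mathcal W$ vanishes outside $B_1$.
Given $\phi \in C_c^\infty(\C)$, let $u \in \mathcal V$ have the same trace as $\phi$ on $\del B_2$.
By \eqref{Meyers}, $\phi - u \in W^{1,p}_0(B_2)$.
We test \eqref{wEqn} with $\phi - u$.
Since $\int A\gr w \cdot \gr u = 0$ and $\int u \, d\nu_w = 0$, we find that \eqref{wEqn} also holds for $\phi$.
Thus the extension of $w$ by zero is harmonic in $\{|z|>1\}$.
It vanishes for $|z|>2$, and hence for $|z| \ge 1$.
\end{proof}

We may now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{mainThm}]
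For $w \in \mathcal W$ with $\|w\|_{L^\infty} < \eps/20$, set $A_w = (1+w)^2A$.
This matrix is symmetric, satisfies $\|A_w - I\| \le 1/2$, and equals $I$ outside $B_1$.
Let $\Lambda_w$ be its Dirichlet-to-Neumann map on $B_2$.

\smallskip
\noindent\emph{Step 1: The change in the boundary data has bounded rank.}
Suppose that $u \in \mathcal V$ vanishes on $K$.
Then $\tilde u = u/(1+w)$ belongs to $H^1(B_2)$ and equals $u$ outside $B_1$.
For $\phi \in C_c^\infty(B_2)$, the symmetry of $A$ and \eqref{wEqn} give
\begin{align*}
\int A_w \gr\tilde u \cdot \gr\phi
&= \int A\left[(1+w)\gr u - u \gr w\right]\cdot\gr\phi \\
&= \int A\gr u \cdot \gr\left[(1+w)\phi\right] - \int A \gr w \cdot \gr(u\phi)
= \int u\phi \, d\nu_w = 0.
\end{align*}
So $\tilde u$ is a solution for $A_w$ with the same Cauchy data as $u$ on $\del B_2$.

Let $X \subset H^{1/2}(\del B_2)$ be the space of traces of such functions $u$.
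It does not depend on $w$, and its codimension is at most $2n+1$ by Proposition \ref{limitProp}.
The symmetric form $\Lambda_w - \Lambda_0$ vanishes when its first argument lies in $X$, and therefore also when its second argument does.
If $\varphi_1, \ldots, \varphi_{2n+1}$ span a complement of $X$, then
\begin{equation}
\label{finiteConds}
\Lambda_w = \Lambda_0 \quad \iff \quad (\Lambda_w - \Lambda_0)(\varphi_i,\varphi_l) = 0 \ \text{ for } 1 \le i,l \le 2n+1.
\end{equation}

\smallskip
\noindent\emph{Step 2: The dimension count.}
Restrict $w$ to a subspace of $\mathcal W$ of finite dimension $M > (2n+1)^2$.
The solution of a coercive Dirichlet problem depends holomorphically on the coefficient in $L^\infty$.
Hence \eqref{finiteConds} is a system of $(2n+1)^2$ holomorphic equations near the origin of $\C^M$, and $w = 0$ is a solution.
The common zero set of $k$ holomorphic functions in $\C^M$ has dimension at least $M-k$ at each of its points, see \cite[Chapter 1]{Chi89}.
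Therefore, the set $\mathcal Z$ of solutions has dimension at least $M - (2n+1)^2 > 0$ at the origin.
In particular, $\mathcal Z$ is uncountable and accumulates at $0$.

\smallskip
\noindent\emph{Step 3: Passing to scalar conductivities in $\Omega$.}
Write $A = \gamma G$, and choose $\Phi$ as in \eqref{iso} with $\Phi(\ol{B_2}) \subset \Omega$.
For $w \in \mathcal Z$, define
$$\gamma_w = \left[(1+w)^2\gamma\right]\circ\Phi^{-1}.$$
Then $\|\gamma_w - 1\|_{L^\infty} < \eps$, and $\gamma_w = 1$ outside $\Phi(\ol{B_1})$.
Since $\re(1+w) > 0$ and $\Phi$ preserves null sets, distinct $w$ give distinct $\gamma_w$.

Let $U \in H^1(\Omega)$ solve \eqref{ePDE} with conductivity $\gamma_0$.
By \eqref{iso}, $u = U \circ \Phi$ solves $L_A u = 0$ in $\Phi^{-1}(\Omega)$.
Inside $B_2$, replace $u$ by the solution for $A_w$ with the same trace, and call the result $\tilde u$.
Because $\Lambda_w = \Lambda_0$, we have $L_{A_w}\tilde u = 0$ in all of $\Phi^{-1}(\Omega)$.
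By \eqref{iso} again, $\tilde u \circ \Phi^{-1}$ solves \eqref{ePDE} in $\Omega$ with conductivity $\gamma_w$.
This solution agrees with $U$ near $\del\Omega$, where both conductivities equal $1$.
Since $U$ was arbitrary, $\Lambda_{\gamma_w} = \Lambda_{\gamma_0}$ for every $w \in \mathcal Z$.
\end{proof}

\section{Convex integration}
\label{ConvS}

This section contains the proof of Theorem \ref{convThm}.
We first describe a set of pairs $(E,J)$ that are related by a matrix in $\mathcal C_{C_0b}$.
We then show that a single lamination moves any pair with $J$ close to $E$ well inside this set.
Throughout, $b$ is smaller than an absolute constant $b_0$.

For $E \in \C^2$, define
$$\mathcal D(E) = |\im(\ol{E_1}E_2)| = |\det(\re E, \im E)|.$$
This quantity is unchanged by a rotation of the coordinates.
Let $\mathcal U$ be the cone of pairs $(E,J) \in \C^2 \times \C^2$ such that $E \neq 0$ and
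$$\mathcal D(E) \ge \tfrac{1}{10}b|E|^2, \qquad |J - cE| \le 10b^2|E| \ \text{ for some } c \in \C \text{ with } |c-1| \le b.$$

\begin{lem}
\label{algLemma}
There are an absolute constant $C_0$ and a continuous map $\mathcal A : \mathcal U \to \mathcal C_{C_0b}$ such that $\mathcal A(E,J)E = J$.
\end{lem}

\begin{proof}
Let $c_0 = \ol E \cdot J/|E|^2$, so that $c_0E$ is the orthogonal projection of $J$ onto $\C E$.
Then $|c_0 - 1| \le 2b$ and $|J/c_0 - E| \le 20b^2|E|$.
The real matrix $P$ with columns $\re E$ and $\im E$ is invertible, with
$$\|P^{-1}\| \le \frac{|E|}{\mathcal D(E)} \le \frac{10}{b|E|}.$$
Hence there is a unique real matrix $N$ with $NE = J/c_0$, and $\|N - I\| \le 200b$.
Since $\ol E \cdot NE = |E|^2$ is real,
$$0 = \im(\ol E \cdot NE) = \re E \cdot N \im E - \im E \cdot N \re E = (N_{12} - N_{21})\det P.$$
So $N$ is symmetric.
The matrix $\mathcal A(E,J) = c_0N$ depends continuously on $(E,J)$.
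It has the required form with $\gamma = c_0\sqrt{\det N}$ and $G = N/\sqrt{\det N}$.
\end{proof}

The next lemma uses a laminate of the two conductivities $1 \pm ib$.
This is where complex coefficients enter the construction.

\begin{lem}
\label{splitLemma}
Suppose that $|E| = 1$ and $|J - E| \le b^2$.
Then there exist a unit vector $\xi \in \R^2$ and $(a_1,a_2) \in \C^2$ with $|(a_1,a_2)| \le b$ such that $\mathcal U$ contains the closed balls of radius $3b^2$ about the two points
$$(E_\pm,J_\pm) = (E \pm a_1\xi,\ J \pm a_2\xi^\perp).$$
\end{lem}

\begin{proof}
A rotation of $\xi$ through a right angle exchanges $|E\cdot\xi|$ and $|E\cdot\xi^\perp|$.
By continuity, we may choose $\xi$ so that these numbers are equal.
Then $\ol{(E\cdot\xi)}(E\cdot\xi^\perp) = \frac12e^{i\vartheta}$ for some real $\vartheta$.
Let $\beta = 0$ if $|\sin\vartheta| \ge b/2$, and let $\beta = ib$ otherwise.
Set
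$$a_1 = -\beta\, E\cdot\xi, \qquad a_2 = \beta\, E\cdot\xi^\perp.$$
Then $1 \le |E_\pm|^2 \le 1+b^2$ and
$$J_\pm - (1\pm\beta)E_\pm = J - E + \beta^2(E\cdot\xi)\xi,$$
which has norm at most $2b^2$.
If $\beta = 0$, then $\mathcal D(E_\pm) = \frac12|\sin\vartheta| \ge b/4$.
If $\beta = ib$, then $|\cos\vartheta| \ge 9/10$ and
$$\mathcal D(E_\pm) = \tfrac12\left|\im\left[(1\pm ib)e^{i\vartheta}\right]\right| = \tfrac12|\sin\vartheta \pm b\cos\vartheta| \ge b/5.$$
Now let $(E',J')$ be within $3b^2$ of $(E_\pm,J_\pm)$.
Then $\mathcal D(E') \ge b/5 - Cb^2$, $\big||E'| - 1\big| \le 4b^2$, and $|J' - (1\pm\beta)E'| \le 9b^2$.
For small $b$, this shows that $(E',J') \in \mathcal U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convThm}]
Write $Z_F = (E_F,J_F)$ and $\ell = |E_{F_0}|$.
By \eqref{EJ} and \eqref{BelIneq},
$$\ell \ge \sqrt2\,(1 - b^2/3)|\del F_0| > 0, \qquad |J_{F_0} - E_{F_0}| \le b^2\ell.$$
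Moreover, \eqref{close} implies that $|Z_F - Z_{F_0}| \le b^2\ell$ in $O$.

Fix $x \in O$, and let $\xi, a_1, a_2$ be given by Lemma \ref{splitLemma} for the pair $Z_{F_0}(x)/\ell(x)$.
Define
$$\pi_x(y) = \max\left\{1 - |y\cdot\xi| - \tfrac b2|y\cdot\xi^\perp|,\ 0\right\}.$$
The support of $\pi_x$ is a closed rhombus $\Diamond_x$.
At almost every point of $\Diamond_x$, the vector $\gr\pi_x$ is at distance $b/2$ from $\xi$ or $-\xi$.
For $t>0$, let $\Psi_{x,t}$ be the Lipschitz map determined by
$$(u_{\Psi_{x,t}}, v_{\Psi_{x,t}})(y) = t\,\ell(x)\, \pi_x\left(\frac{y-x}{t}\right)(a_1,-ia_2).$$
Almost everywhere in $x + t\Diamond_x$, the pair $Z_{\Psi_{x,t}}$ is within $b^2\ell(x)/2$ of one of the pairs $\pm\ell(x)(a_1\xi, a_2\xi^\perp)$.

We consider only those $t$ for which $x + t\Diamond_x \subset O$ and $|Z_{F_0} - Z_{F_0}(x)| \le b^2\ell(x)/2$ on $x + t\Diamond_x$.
By continuity, all small $t$ qualify, and $\ell \le 2\ell(x)$ on these rhombi.
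If $F$ satisfies \eqref{close}, then almost everywhere in $x + t\Diamond_x$, the distance from $Z_{F+\Psi_{x,t}}/\ell(x)$ to one of the two points in Lemma \ref{splitLemma} is at most
$$2b^2 + \tfrac12b^2 + \tfrac12b^2 = 3b^2.$$
Thus $Z_{F+\Psi_{x,t}} \in \mathcal U$ a.e.\ in this rhombus.

All of the rhombi are similar to each other.
By Vitali's covering theorem, countably many disjoint rhombi $x_k + t_k\Diamond_{x_k}$ cover almost all of $O$.
Set $\Psi = \sum_k\Psi_{x_k,t_k}$.
The terms have disjoint supports in $O$ and uniformly bounded Lipschitz constants, so $\Psi$ is Lipschitz and vanishes outside $O$.
It depends only on $F_0$, and $Z_{F+\Psi} \in \mathcal U$ a.e.\ in $O$ for every $F$ that satisfies \eqref{close}.
With $\mathcal A$ from Lemma \ref{algLemma}, define $A_F = \mathcal A(Z_{F+\Psi})$.
Then $J_{F+\Psi} = A_FE_{F+\Psi}$ a.e., and the last assertion of the theorem follows from the continuity of $\mathcal A$.
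\end{proof}

\begin{thebibliography}{DKW20}

\bibitem[AIM09]{AIM09}
K.~Astala, T.~Iwaniec, and G.~Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem[Ale12]{Ale12}
G.~Alessandrini, \emph{Strong unique continuation for general elliptic equations in 2D}, J. Math. Anal. Appl. \textbf{386} (2012), 669--676.

\bibitem[ALP16]{ALP16}
K.~Astala, M.~Lassas, and L.~P\"aiv\"arinta, \emph{The borderlines of invisibility and visibility in Calder\'on's inverse problem}, Anal. PDE \textbf{9} (2016), 43--98.

\bibitem[AP06]{AP06}
K.~Astala and L.~P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. \textbf{163} (2006), 265--299.

\bibitem[BF11]{BF11}
E.~Beretta and E.~Francini, \emph{Lipschitz stability for the electrical impedance tomography problem: the complex case}, Comm. Partial Differential Equations \textbf{36} (2011), 1723--1749.

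\bibitem[BTW20]{BTW20}
E.~Bl{\aa}sten, L.~Tzou, and J.-N.~Wang, \emph{Uniqueness for the inverse boundary value problem with singular potentials in 2D}, Math. Z. \textbf{295} (2020), 1521--1535.

\bibitem[BU97]{BU97}
R.~Brown and G.~Uhlmann, \emph{Uniqueness in the inverse conductivity problem for nonsmooth conductivities in two dimensions}, Comm. Partial Differential Equations \textbf{22} (1997), 1009--1027.

\bibitem[Buk08]{Buk08}
A.~L.~Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. \textbf{16} (2008), 19--33.

\bibitem[Cal80]{Cal80}
A.~P.~Calder\'on, \emph{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., Rio de Janeiro, 1980, 65--73.

\bibitem[Chi89]{Chi89}
E.~M.~Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

\bibitem[CP12]{CP12}
A.~Coffman and Y.~Pan, \emph{Smooth counterexamples to strong unique continuation for a Beltrami system in $\C^2$}, Comm. Partial Differential Equations \textbf{37} (2012), 2228--2244.

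\bibitem[DKN20]{DKN20}
T.~Daud\'e, N.~Kamran, and F.~Nicoleau, \emph{On nonuniqueness for the anisotropic Calder\'on problem with partial data}, Forum Math. Sigma \textbf{8} (2020), e7.

\bibitem[DKW20]{DKW20}
B.~Davey, C.~Kenig, and J.-N.~Wang, \emph{Improved quantitative unique continuation for complex-valued drift equations in the plane}, arXiv preprint, April 2020.

\bibitem[Fei26]{Fei26}
A.~Feizmohammadi, \emph{The planar Calder\'on problem for $L^p$ potentials}, arXiv:2609.28047 (2026).

\bibitem[Fra00]{Fra00}
E.~Francini, \emph{Recovering a complex coefficient in a planar domain from the Dirichlet-to-Neumann map}, Inverse Problems \textbf{16} (2000), 107--119.

\bibitem[LTV17]{LTV17}
E.~Lakshtanov, J.~Tejero, and B.~Vainberg, \emph{Uniqueness in the inverse conductivity problem for complex-valued Lipschitz conductivities in the plane}, SIAM J. Math. Anal. \textbf{49} (2017), 3766--3775.

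\bibitem[Mey63]{Mey63}
N.~G.~Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa \textbf{17} (1963), 189--206.

\bibitem[M\v{S}03]{MS03}
S.~M\"uller and V.~\v{S}ver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. \textbf{157} (2003), 715--742.

\bibitem[Nac96]{Nac96}
A.~Nachman, \emph{Global uniqueness for a two-dimensional inverse boundary value problem}, Ann. of Math. \textbf{143} (1996), 71--96.

\bibitem[OAI26]{OAI26}
OpenAI, preprint on non-uniqueness for bounded measurable real conductivities in three dimensions, 2026. Cited from memory; the bibliographic details have not been verified.

\bibitem[Pli63]{Pli63}
A.~Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. \textbf{11} (1963), 95--100.

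\bibitem[Ros10]{Ros10}
J.-P.~Rosay, \emph{Uniqueness in rough almost complex structures, and differential inequalities}, Ann. Inst. Fourier \textbf{60} (2010), 2261--2273.

\bibitem[Syl90]{Syl90}
J.~Sylvester, \emph{An anisotropic inverse boundary value problem}, Comm. Pure Appl. Math. \textbf{43} (1990), 201--232.

\end{thebibliography}

\end{document}
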